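\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{thm}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bl}{Bl}

\title{On the volume and the Betti numbers of fourfolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the volume of a smooth complex projective variety of general type with its Betti numbers. In dimension at most three the Betti numbers are known to bound the volume. We prove that this fails in dimension four, and in every higher dimension: we construct simply connected varieties of general type with the same Hodge numbers and arbitrarily large volume. They come from a smooth fourfold of general type which has cyclic \'etale covers of every degree with unchanged rational cohomology. We also give an application to holomorphic one-forms.
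\end{abstract}

\maketitle

\section{Introduction}

We ask how much of the birational geometry of a smooth complex projective variety of general type is controlled by its Betti numbers. The basic invariant is the volume, which measures the growth of the plurigenera. For a curve it is determined by the first Betti number. For a surface it is bounded in terms of the second, by the Bogomolov--Miyaoka--Yau inequality. The minimal model of a threefold is in general singular; Cascini and Tasin \cite{CT} showed that the singularities can be controlled, and that the Betti numbers again bound the volume.

The corresponding problem for fourfolds has remained open. A bound on the volume has strong consequences. It implies birational boundedness and, by a theorem of Martinelli, Schreieder and Tasin \cite{MST}, a bound on the number of minimal models. This is how the topological bound conjectured by Cascini and Lazi\'c \cite{CL} was proved for threefolds. Chern numbers are known not to be bounded by topology in general, by the work of Kotschick \cite{Kot} and of Schreieder and Tasin \cite{ST}, but those results do not address the volume.

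We settle the problem in the negative. For every $n\geq 4$ we construct simply connected smooth projective $n$-folds of general type $Y_N$, $N\geq 1$, whose Hodge numbers do not depend on $N$ and whose volume is proportional to $N$ (Theorem \ref{main}). Hence the Betti numbers bound the volume exactly in dimension at most three (Corollary \ref{iff}).

The construction starts from a quotient of a product of four curves by $(\Z/3)^2$. Quotients of this kind are known as examples of varieties of general type with $\chi(\cO)=0$: the first is the threefold of Ein and Lazarsfeld \cite{EL}, and others are due to Chen, Debarre and Jiang \cite{CDJ} and to Chen and Jiang \cite{CJ}. Debarre, Jiang and Lahoz \cite{DJL} used related quotients to construct singular varieties of general type with the rational cohomology of a torus. For such singular varieties it is easy to increase the volume without changing the rational cohomology. The difficulty lies in resolving the singularities, which normally adds cohomology in proportion to the volume. Our main observation is that for one four dimensional quotient the worst singular points can be resolved at no cost.

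In Section \ref{motivation} we recall the situation in low dimension, and in Section \ref{basics} we collect what we need about quotient singularities. In Section \ref{quotient} we describe the quotient and its resolution $X$. In Section \ref{cohomology} we compute the cohomology of $X$ with local coefficients, and we show that $X$ has cyclic \'etale covers of every degree with the same rational cohomology (Theorem \ref{covers}). This already settles the problem for fourfolds. Section \ref{pi1} concerns fundamental groups. In Section \ref{volume} we prove the main theorem and interpret the construction in terms of holomorphic one-forms, where it is related to the recent examples of Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CK,CKSW1,CKSW2}.

All varieties are complex, and Betti numbers are taken with rational coefficients.

\section{Motivation: surfaces and threefolds}\label{motivation}

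\begin{definition}
The volume of a smooth projective variety $X$ of dimension $n$ is
$$\vol(X)=\limsup_{m\to\infty}\frac{n!\,h^0(X,mK_X)}{m^n}.$$
$X$ is of general type if $\vol(X)>0$.
\end{definition}

If $X$ is birational to a projective variety $V$ with canonical singularities and $K_V$ ample, then $\vol(X)=K_V^n$.

A curve of general type has $\vol(X)=b_1(X)-2$. A surface of general type with minimal model $S$ has $\vol(X)=K_S^2\leq 3c_2(S)\leq 3(2+b_2(X))$.

\begin{thm}[Cascini--Tasin, \cite{CT}]\label{CTthm}
The volume of a smooth projective threefold is bounded by a constant which depends only on its Betti numbers.
\end{thm}

The volume of a minimal threefold is bounded by a multiple of $K\cdot c_2$. By Reid's Riemann--Roch formula \cite{Reid}, this number is the sum of $-24\chi(\cO)$ and of a contribution from each singular point of index greater than one. These contributions are in turn bounded in terms of the second Betti number of a smooth model. Smoothness is essential:

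\begin{ex}\label{ELex}
Let $D\to E$ be a double cover of an elliptic curve branched at two points, and let $V$ be the quotient of $D^3$ by the diagonal involution, as in \cite{EL}. Then $K_V$ is ample and $V$ has $8$ terminal singular points. The argument of Section \ref{cohomology} gives cyclic \'etale covers $V_N\to V$ of every degree $N$ with the same rational cohomology as $V$. But $V_N$ has $8N$ singular points, and any resolution of it has $b_2\geq 8N$.
\end{ex}

In dimension four the terminal singularities can form curves. The preimage of an elliptic curve under an \'etale cover can be a single elliptic curve, of large canonical degree. In a quotient of a product such curves meet one another, and the number of intersection points grows with the degree of the cover. We thus need a resolution to which these points contribute nothing.

\section{Quotient singularities, rational homology manifolds, fundamental groups}\label{basics}

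\subsection{Quotient singularities}
We write $\frac1r(a_1,\dots,a_n)$ for the quotient of $\C^n$ by the group of $r$-th roots of unity acting with weights $a_1,\dots,a_n$. The age of a matrix of finite order with eigenvalues $e^{2\pi i\theta_j}$, $0\leq\theta_j<1$, is $\sum_j\theta_j$.

\begin{thm}[Reid--Tai, see \cite{Reid}]\label{RT}
Let $G\subset GL_n(\C)$ be a finite group without reflections. Then $\C^n/G$ is canonical if and only if every element of $G$ other than the identity has age at least $1$.
\end{thm}

\subsection{Rational homology manifolds}
A variety $W$ of dimension $n$ with quotient singularities is a rational homology manifold. In particular its dualizing complex with complex coefficients is $\C_W[2n]$.

\begin{lemma}\label{blowup}
Let $\rho:W'\to W$ be a birational morphism of projective fourfolds with quotient singularities, which is an isomorphism outside a smooth, possibly disconnected, closed curve $\Gamma\subset W$. Assume that the fiber over every point of $\Gamma$ is a surface with the Betti numbers of $\PP^2$. Then
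$$R\rho_*\C_{W'}\simeq \C_W\oplus\C_\Gamma[-2]\oplus\C_\Gamma[-4].$$
\end{lemma}

\begin{proof}
Both varieties are rational homology manifolds, so the Verdier dual of $\C_W\to R\rho_*\C_{W'}$ is, up to a shift, a morphism $R\rho_*\C_{W'}\to\C_W$. The composition of the two is the identity on $W\setminus\Gamma$, hence everywhere. Thus $R\rho_*\C_{W'}\simeq\C_W\oplus\mathcal K$ for some complex $\mathcal K$.

By proper base change $\mathcal K$ is supported on $\Gamma$, and its stalk at $x\in\Gamma$ is the reduced cohomology of $\rho^{-1}(x)$. Let $\eta\in H^2(W',\C)$ be an ample class. The restrictions of $\eta$ and $\eta^2$ to $\rho^{-1}(x)$ are nonzero, so they form a basis of this reduced cohomology. We view $\eta$ and $\eta^2$ as a morphism $\C_W[-2]\oplus\C_W[-4]\to R\rho_*\C_{W'}$. Its projection to $\mathcal K$ is then a quasi-isomorphism after restriction to $\Gamma$.
\end{proof}

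Note that $\rho$ need not be topologically locally trivial along $\Gamma$.

\subsection{Fundamental groups}

\begin{thm}[Armstrong, \cite{Arm}]\label{armstrong}
Let a group $G$ act faithfully and properly discontinuously on a path connected, simply connected, locally compact metric space $M$. Then $\pi_1(M/G)$ is the quotient of $G$ by the subgroup generated by the elements which have a fixed point.
\end{thm}

\begin{thm}[Koll\'ar, Theorem 7.8 in \cite{Kol}]\label{kollar}
A resolution of a variety with quotient singularities induces an isomorphism of fundamental groups.
\end{thm}

\section{A quotient of a product of curves; singularities and resolution}\label{quotient}

\subsection{The curve and the group}
Let $\zeta=e^{2\pi i/3}$. Fix an elliptic curve $E=\C/\Lambda$ and a point $p\in E$ with $2p\neq0$. On $\PP^1=E/\pm1$ we mark the four branch points and the image of $p$. We assign the transpositions $(12),(12),(12),(23)$ to the four branch points, and the inverse of their product, a $3$-cycle, to the fifth point. This defines a connected Galois cover $C\to\PP^1$ with group $S_3$.

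Let $\tau\in S_3$ have order $3$ and let $j\in S_3$ have order $2$. Then $C/\langle\tau\rangle=E$, and $j$ induces $-1$ on $E$. The cyclic triple cover $g:C\to E$ is branched exactly at $\pm p$, so $\deg K_C=4$. Since $j\tau j=\tau^{-1}$ and $j$ exchanges the two fixed points of $\tau$, we can name these points $c_+$ and $c_-$ so that $\tau$ acts on the tangent line at $c_\pm$ by $\zeta^{\pm1}$.

\begin{definition}
Let $H=\{(s,\ t,\ s+t,\ s-t)\ :\ s,t\in\F_3\}\subset\F_3^4$, the tetracode, and let $H_i=\{h\in H: h_i=0\}$ for $i=1,\dots,4$.
\end{definition}

\begin{lemma}\label{code}
Every nonzero element of $H$ has exactly one zero coordinate, and $H_1,\dots,H_4$ are the four subgroups of order $3$ of $H$. Moreover $H^\perp=H$ for the standard bilinear form on $\F_3^4$.
\end{lemma}

\begin{proof}
The kernels of the linear forms $s,t,s+t,s-t$ are the four lines in $\F_3^2$. The generators $(1,0,1,1)$ and $(0,1,1,-1)$ are isotropic and orthogonal to each other, and $\dim H=2$.
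\end{proof}

\subsection{The singularities}
We let $h\in\F_3^4$ act on $C^4$ by $(\tau^{h_1},\dots,\tau^{h_4})$.

\begin{definition}
Let $V=C^4/H$ and $A=E^4$, and let $u:V\to A$ be the natural map. It is a Galois cover with group $\F_3^4/H$, of order $9$.
\end{definition}

\begin{proposition}\label{canonical}
$V$ has canonical singularities, $K_V$ is ample and $K_V^4=2048/3$.
\end{proposition}

\begin{proof}
At a fixed point, a nonzero element of $H$ has three eigenvalues in $\{\zeta,\zeta^2\}$, by Lemma \ref{code}. It is therefore not a reflection and has age at least $1$, so Theorem \ref{RT} applies. The map $C^4\to V$ is \'etale in codimension one. Hence $K_V$ is ample and $K_V^4=4!\cdot4^4/9$.
\end{proof}

The fixed locus of $H_i$ consists of $8$ copies of $C$: the $i$-th coordinate is arbitrary and the other three lie in $\{c_+,c_-\}$. As $i$ varies we obtain $32$ curves, which we call the \emph{axes}. Two axes can only meet at one of the $16$ points of $\{c_+,c_-\}^4$, which we call the \emph{vertices}. Four axes pass through each vertex. The stabilizer of a vertex is $H$, the stabilizer of any other point of an axis has order $3$, and elsewhere the action is free.

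Each axis is $H$-invariant, and $H$ acts on it through $\langle\tau\rangle$. Its image in $V$ is thus a smooth curve, which $u$ maps isomorphically onto a translate of one of the four factors of $A$.

\begin{definition}
An axis fixed by $H_i$ is \emph{of the first kind} if $H_i$ acts on its normal bundle by scalars, and \emph{of the second kind} otherwise.
\end{definition}

For each $i$ there are $2$ axes of the first kind and $6$ of the second. Away from the vertices the transversal singularity of $V$ is $\frac13(1,1,1)$ for the first kind and $\frac13(1,1,2)$ for the second.

\begin{lemma}\label{vertex}
Exactly one axis of the first kind passes through each vertex. In particular the $8$ axes of the first kind are disjoint.
\end{lemma}

\begin{proof}
Consider the vertex $(c_{\epsilon_1},\dots,c_{\epsilon_4})$, with $\epsilon\in\{\pm1\}^4$. The element $h$ acts on the tangent space with eigenvalues $\zeta^{\epsilon_kh_k}$. Three nonzero elements of $\F_3$ are equal if and only if their sum is zero. Hence the axis through this vertex fixed by $H_i$ is of the first kind if and only if the linear form $h\mapsto\sum_k\epsilon_kh_k$ vanishes on $H_i$. Since $\epsilon$ has no zero coordinate, $\epsilon\notin H=H^\perp$. The form is thus nonzero on $H$, and its kernel is exactly one of the $H_i$.
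\end{proof}

\subsection{The resolution}
Let $Z$ be the blowup of $C^4$ along the axes of the first kind. Set $V'=Z/H$, and let $\rho_1:V'\to V$ be the induced morphism. The next statement is the key point: this one blowup removes the special singularities at the vertices.

\begin{proposition}\label{first}
\begin{enumerate}
\item The nontrivial fibers of $\rho_1$ are $\PP^2$ or quotients of $\PP^2$ by $\Z/3$.
\item The singular locus of $V'$ is the disjoint union of $24$ smooth curves, the images of the strict transforms of the axes of the second kind. At every point of these curves $V'$ is locally analytically isomorphic to $\C\times\frac13(1,1,2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{vertex} every vertex lies on an axis of the first kind, so it suffices to work near such an axis. After renumbering the factors we can write it as $C\times\{o\}$, with $o\in\{c_+,c_-\}^3$. Let $U\subset C^3$ be a small invariant polydisc around $o$, with coordinates $x_2,x_3,x_4$ in which $\tau$ acts linearly. The group $H_1$ acts trivially on $C$ and by scalars on $U$. Hence $U'=(\Bl_oU)/H_1$ is smooth, with charts
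$$\big(x_k^3,\ x_l/x_k,\ x_m/x_k\big),\qquad\{k,l,m\}=\{2,3,4\},$$
and it contains the exceptional divisor $\PP^2$. The corresponding open subset of $V'$ is the quotient of $C\times U'$ by $H/H_1\simeq\Z/3$. This proves (1).

Let $k\in\{2,3,4\}$ and let $h$ generate $H_k$. Then $h$ also generates $H/H_1$. It fixes $x_k$ and multiplies $x_l$ and $x_m$ by primitive cube roots of unity. These two roots are different: otherwise, subtracting from $h$ a suitable element of $H_1$, we would obtain a nonzero element of $H$ with two zero coordinates. Thus $h$ has the three eigenvalues $1,\zeta,\zeta^2$ on $U$, and its only fixed points on $\PP^2$ are the three coordinate points.

It follows that $H/H_1$ acts freely on $C\times\PP^2$ outside six points. Consider the one given by $c_\pm$ and by the $k$-th coordinate point, and let $x_1$ be a linearizing coordinate on $C$ at $c_\pm$. On the local coordinates
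$$x_1,\quad x_k^3,\quad x_l/x_k,\quad x_m/x_k$$
the element $h$ acts with eigenvalues $\zeta^{\pm1},1,\zeta,\zeta^2$, up to the order of the last two. The quotient is $\C\times\frac13(1,1,2)$. Its singular curve is the line with coordinate $x_k^3$, which comes from the strict transform of the axis fixed by $H_k$. The three axes of the second kind through a vertex thus pass through three different points of $V'$. This proves (2).
\end{proof}

The singularity $\frac13(1,1,2)$ is resolved in two standard steps. The weighted blowup with weights $\frac13(1,1,2)$ has exceptional divisor $\PP(1,1,2)$ and leaves a single singular point, of type $\frac12(1,1,1)$. The ordinary blowup of that point is smooth, with exceptional divisor $\PP^2$.

The first step extracts the only divisor of discrepancy $\frac13$, and this remains true after taking the product with $\C$. The ideals of functions vanishing to a given order along this divisor therefore do not depend on the local coordinates, and they glue to ideal sheaves on $V'$. So both steps can be performed along the singular curves of $V'$. We obtain birational morphisms of projective varieties with quotient singularities
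\begin{equation}\label{tower}
X\xrightarrow{\ \rho_3\ }V''\xrightarrow{\ \rho_2\ }V'\xrightarrow{\ \rho_1\ }V,
\end{equation}
with $X$ smooth. Let $a:X\to A$ be their composition with $u$.

\begin{corollary}\label{centers}
$X$ is a smooth projective fourfold of general type, with $\vol(X)=2048/3$. The morphisms $\rho_1,\rho_2,\rho_3$ satisfy the hypotheses of Lemma \ref{blowup}, and their centers have respectively $8$, $24$ and $24$ components. Each of these $56$ curves maps isomorphically onto a translate of a factor of $A$.
\end{corollary}

\begin{proof}
The first statement is Proposition \ref{canonical}. The nontrivial fibers are $\PP^2$, $\PP^2/(\Z/3)$ and $\PP(1,1,2)$, which all have the Betti numbers of $\PP^2$. Each component of a center maps isomorphically onto the image of an axis in $V$.
\end{proof}

\section{Cohomology with local coefficients (and cyclic covers)}\label{cohomology}

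\begin{proposition}\label{decomposition}
The complex $Ra_*\C_X$ is a direct sum of shifts of sheaves of the form $\mathcal F_1\boxtimes\mathcal F_2\boxtimes\mathcal F_3\boxtimes\mathcal F_4$, where the $\mathcal F_i$ are constructible sheaves on $E$ and at least one of them is the constant sheaf $\C_E$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{blowup} to the three morphisms in \eqref{tower}. Since $u$ is finite, Corollary \ref{centers} gives
\begin{equation}\label{dec1}
Ra_*\C_X\simeq u_*\C_V\oplus\bigoplus_{\nu=1}^{56}\big(\C_{E_\nu}[-2]\oplus\C_{E_\nu}[-4]\big),
\end{equation}
where the $E_\nu\subset A$ are translates of factors, not necessarily distinct. Each $\C_{E_\nu}$ is the exterior product of $\C_E$ and three skyscraper sheaves.

Let $g_*\C_C=\mathcal L_0\oplus\mathcal L_1\oplus\mathcal L_2$ be the decomposition into eigensheaves of $\tau$, with $\mathcal L_0=\C_E$. Taking $H$-invariants in the direct image of $\C_{C^4}$ we find
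\begin{equation}\label{dec2}
u_*\C_V=\bigoplus_{\beta\in H^\perp}\mathcal L_{\beta_1}\boxtimes\mathcal L_{\beta_2}\boxtimes\mathcal L_{\beta_3}\boxtimes\mathcal L_{\beta_4}.
\end{equation}
By Lemma \ref{code} every $\beta\in H^\perp$ has a zero coordinate.
\end{proof}

\begin{corollary}\label{vanishing}
Let $M_1,\dots,M_4$ be nontrivial local systems of rank one on $E$, and let $M=M_1\boxtimes\dots\boxtimes M_4$. Then $H^q(X,a^*M)=0$ for all $q$.
\end{corollary}

\begin{proof}
By the projection formula $H^*(X,a^*M)=H^*(A,Ra_*\C_X\otimes M)$. By the K\"unneth formula each summand in Proposition \ref{decomposition} contributes a shift of $\bigotimes_iH^*(E,\mathcal F_i\otimes M_i)$. One of these factors is $H^*(E,M_i)$, and a nontrivial local system of rank one on an elliptic curve has no cohomology.
\end{proof}

\begin{definition}\label{XN}
Fix a surjective homomorphism $\psi:\Lambda\to\Z$. For $N\geq1$ let
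$$\Lambda_N=\{(\lambda_1,\dots,\lambda_4)\in\Lambda^4\ :\ \psi(\lambda_1)+\dots+\psi(\lambda_4)\equiv0 \bmod N\}.$$
Set $A_N=\C^4/\Lambda_N$, $\ V_N=V\times_AA_N$ and $X_N=X\times_AA_N$.
\end{definition}

\begin{thm}\label{covers}
For every $N\geq1$ the cyclic \'etale cover $X_N\to X$, of degree $N$, induces an isomorphism
$$H^*(X,\Q)\xrightarrow{\ \sim\ }H^*(X_N,\Q)$$
of graded algebras and of Hodge structures. $X_N$ is a smooth connected projective fourfold of general type, and $\vol(X_N)=2048N/3$.
\end{thm}

\begin{proof}
Let $M_0$ be the local system on $E$ with monodromy $\lambda\mapsto e^{2\pi i\psi(\lambda)/N}$. It has order exactly $N$. We have
$$H^*(X_N,\C)=\bigoplus_{k=0}^{N-1}H^*\big(X,\ a^*(M_0^{\otimes k}\boxtimes M_0^{\otimes k}\boxtimes M_0^{\otimes k}\boxtimes M_0^{\otimes k})\big).$$
The terms with $k\neq0$ vanish by Corollary \ref{vanishing}. Hence the pullback, which respects products and Hodge structures, is bijective. In particular $X_N$ is connected. It is a resolution of $V_N$, which is \'etale of degree $N$ over $V$. The volume is then given by Proposition \ref{canonical}.
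\end{proof}

\begin{remark}\label{betti}
The sheaves $\mathcal L_1$ and $\mathcal L_2$ have cohomology only in degree $1$, of dimension $2$. By \eqref{dec1} and \eqref{dec2} the Poincar\'e polynomial of $X_N$ is
$$(1+t)^8+64\,t^3(1+t)^2+56\,(t^2+t^4)(1+t)^2.$$
Thus $(b_1,b_2,b_3,b_4)=(8,84,232,310)$. The Euler characteristic is $0$, as it must be. The variety $V_N$ has $16N$ points over the vertices, but only $32$ irreducible curves of singularities, each of canonical degree $4N/3$. This should be compared with Example \ref{ELex}.
\end{remark}

\section{The fundamental group (and simply connected quotients)}\label{pi1}

We denote by $\HH$ the upper half plane.

\begin{proposition}\label{piV}
The maps $u$ and $a$ induce isomorphisms $\pi_1(X)\simeq\pi_1(V)\simeq\pi_1(A)=\Lambda^4$.
\end{proposition}

\begin{proof}
By Theorem \ref{kollar} it is enough to consider $V$. Let $\Delta$ be the group of all lifts of the powers of $\tau$ to the universal cover $\HH$ of $C$, and let $\delta:\Delta\to\F_3$ record the power. Let $T\subset\Delta$ be the subgroup generated by the elements with a fixed point. Since $\HH/\Delta=E$, Theorem \ref{armstrong} gives $\Delta/T=\Lambda$. A nontrivial element with a fixed point has order $3$ and is not in $\ker\delta$. So $T$ is generated by the set $\Sigma$ of the elements $\sigma$ which have a fixed point and satisfy $\delta(\sigma)=1$.

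\smallskip
\noindent{\it Claim 1: $T_0=T\cap\ker\delta$ is generated by the elements $\sigma'\sigma^{-1}$ with $\sigma,\sigma'\in\Sigma$.}

\noindent{\it Proof of Claim 1.} The set $\Sigma$ is stable under conjugation, so these elements generate a normal subgroup of $T$, contained in $T_0$. The quotient of $T$ by it is generated by one element of order at most $3$, while $T_0$ has index $3$.

\smallskip
Now $V=\HH^4/\Pi$, where $\Pi\subset\Delta^4$ is the preimage of $H$.

\smallskip
\noindent{\it Claim 2: The elements of $\Pi$ with a fixed point generate $\Pi\cap T^4$.}

\noindent{\it Proof of Claim 2.} Let $\Pi'$ be the subgroup they generate; clearly $\Pi'\subset\Pi\cap T^4$. For $h\in H$ and $\sigma\in\Sigma$ the element $(\sigma^{h_1},\dots,\sigma^{h_4})$ has a fixed point, so $\Pi'$ surjects onto $H$. Given $i$, choose $h$ with $h_i=1$ and replace the $i$-th entry of this element by $\sigma'\in\Sigma$. The result still lies in $\Pi$ and has a fixed point. The ratio of the two elements has $\sigma'\sigma^{-1}$ in the $i$-th place and the identity elsewhere. By Claim 1, $\Pi'$ contains $T_0^4$, which is the kernel of $\Pi\cap T^4\to H$.

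\smallskip
The map $\Pi\to\Delta^4/T^4=\Lambda^4$ is surjective, because $\delta(T)=\F_3$. We conclude by Theorem \ref{armstrong}.
\end{proof}

The involution $(j,j,j,j)$ of $C^4$ normalizes $H$, so it descends to an involution $J$ of $V$, which covers $-1$ on $A$. It permutes the axes of the first kind, hence it lifts to $V'$. It then lifts to $X$, since $\rho_2$ and $\rho_3$ are intrinsic. We let $J$ act on $V_N$ and $X_N$ together with $-1$ on $A_N$.

Fix $n\geq4$ and put $k=n-4$. Let $B$ be a curve of genus $2$. Let $\iota$ be the involution of $V_N\times B^k$, and of $X_N\times B^k$, given by $J$ on the first factor and by the hyperelliptic involution on each copy of $B$.

\begin{lemma}\label{fixed}
The involution $\iota$ has exactly $256\cdot6^k$ fixed points on $V_N\times B^k$. They are smooth points, at which $\iota$ acts by $-1$ on the tangent space. The same holds on $X_N\times B^k$.
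\end{lemma}

\begin{proof}
A fixed point of $J$ on $V_N$ lies over one of the $256$ points of $A_N$ killed by $2$. Since $2p\neq0$, the cover $V_N\to A_N$ is \'etale over these points, and $X_N\to V_N$ is an isomorphism over them. Each fiber is a torsor under $\F_3^4/H$, and conjugation by $J$ is multiplication by $-1$ on this group of odd order. Hence $J$ has exactly one fixed point in each fiber, and acts there by $-1$ as it does on $A_N$. The hyperelliptic involution has $6$ fixed points.
\end{proof}

\begin{proposition}\label{simply}
The variety $W_N=(V_N\times B^k)/\iota$ is simply connected.
\end{proposition}

\begin{proof}
By Proposition \ref{piV} the universal cover of $V_N\times B^k$ is $\widehat V\times\HH^k$, with $\widehat V=V\times_A\C^4$. Then $W_N$ is the quotient of this space by the group $\Theta$ of all lifts of $\iota$ and of the identity. It contains $\Lambda_N\times\pi_1(B)^k$ with index $2$. By Theorem \ref{armstrong} it suffices to show that the lifts of $\iota$ with a fixed point generate $\Theta$.

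The lifts to $\widehat V$ of the involution of $V_N$ are the maps $(v,z)\mapsto(Jv,\lambda-z)$, with $\lambda\in\Lambda_N$. Such a lift is an involution which preserves the fiber over $z=\lambda/2$. This fiber consists of $9$ points, so the lift has a fixed point. Every element of $\Lambda_N$ is a product of two of these lifts.

The quotient of $B$ by the hyperelliptic involution is simply connected. Hence, by Theorem \ref{armstrong}, $\pi_1(B)$ is generated by the products of two lifts of that involution which both have a fixed point.

A lift of $\iota$ is a choice of a lift on each factor, and it has a fixed point if each of them does. Changing the choice on one factor at a time, we see that the lifts with a fixed point generate a subgroup which contains $\Lambda_N\times\pi_1(B)^k$. It also contains a lift of $\iota$, so it is $\Theta$.
\end{proof}

\section{Volume, Betti numbers and holomorphic one-forms}\label{volume}

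\subsection{The volume}

\begin{thm}\label{main}
For every $n\geq4$ there are simply connected smooth projective $n$-folds of general type $Y_N$, $N\geq1$, such that
\begin{enumerate}
\item for every $q$ the Hodge structure $H^q(Y_N,\Q)$ is independent of $N$, up to isomorphism; in particular so are the Hodge and Betti numbers;
\item $\vol(Y_N)=\dfrac{2^{n+3}\,n!}{9}\,N$.
\end{enumerate}
\end{thm}

\begin{proof}
We blow up the fixed points of $\iota$ on $X_N\times B^k$ and let $Y_N$ be the quotient by $\iota$. By Lemma \ref{fixed} the fixed locus of $\iota$ on the blowup is the exceptional divisor. Hence $Y_N$ is smooth and projective. It is a resolution of $W_N$, which has quotient singularities. So $Y_N$ is simply connected, by Proposition \ref{simply} and Theorem \ref{kollar}.

The cohomology of $Y_N$ is the direct sum of $H^*(X_N\times B^k,\Q)^\iota$ and of $256\cdot6^k$ copies of $\Q(-i)$ in degree $2i$, for each $i=1,\dots,n-1$. The isomorphism of Theorem \ref{covers} commutes with $J$, so the first summand does not depend on $N$. This proves (1).

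The singularities of $W_N$ are locally those of $V_N\times B^k$, together with points of type $\frac12(1,\dots,1)$. They are canonical by Proposition \ref{canonical} and Theorem \ref{RT}. The double cover $V_N\times B^k\to W_N$ is \'etale in codimension one. Therefore $K_{W_N}$ is ample and
$$\vol(Y_N)=K_{W_N}^n=\frac12\cdot\frac{n!}{4!}\cdot\frac{2048N}{3}\cdot2^{n-4}=\frac{2^{n+3}\,n!}{9}\,N.\qedhere$$
\end{proof}

\begin{corollary}\label{iff}
The volume of smooth projective $n$-folds of general type is bounded in terms of their Betti numbers if and only if $n\leq3$. The same holds with Hodge numbers in place of Betti numbers.
\end{corollary}

\begin{proof}
For $n\leq3$ see Section \ref{motivation} and Theorem \ref{CTthm}. For $n\geq4$ apply Theorem \ref{main}.
\end{proof}

\begin{ex}
Let $n=4$. The involution $J$ acts by $(-1)^q$ on $H^q(A)$. It exchanges the summands $\beta$ and $-\beta$ in \eqref{dec2}, and it preserves none of the $56$ centers, since $j$ exchanges $c_+$ and $c_-$. From Remark \ref{betti} we find that the simply connected fourfolds $Y_N$ have
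$$b_2=312,\qquad b_3=88,\qquad b_4=446,\qquad\vol(Y_N)=1024N/3.$$
\end{ex}

\subsection{Interpretation in terms of one-forms}
Schreieder \cite{Sch} introduced the following condition on a holomorphic one-form $\alpha$ on a smooth projective variety $X$: for every finite \'etale cover $X'\to X$, the complex $(H^*(X',\C),\alpha\wedge)$ is exact. A form without zeros satisfies it. Conversely, in dimension at most three the existence of such an $\alpha$ implies the existence of a holomorphic one-form without zeros \cite{Sch,HS}. This converse was recently shown to be false in general \cite{CKSW1,CKSW2}. Our fourfold shows that it fails in the first possible dimension, and for a variety of general type.

\begin{corollary}\label{aomoto}
Let $X$ be the fourfold in \eqref{tower} and let $\alpha=a^*(\sum_i\gamma_i\,dz_i)$, with all $\gamma_i\neq0$. Then $(H^*(X',\C),\alpha\wedge)$ is exact for every finite \'etale cover $X'\to X$. On the other hand every holomorphic one-form on $X$ has a zero.
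\end{corollary}

\begin{proof}
By Proposition \ref{piV} the cover is pulled back from $A$. Hence $H^*(X',\C)$ is, as a module over $H^*(A,\C)$, a direct sum of modules $H^*(A,Ra_*\C_X\otimes M)$, with $M=M_1\boxtimes\dots\boxtimes M_4$ of rank one. By Proposition \ref{decomposition} the complex is a direct sum of shifts of tensor products of four complexes, one of which is $(H^*(E,M_i),\gamma_i\,dz\,\wedge)$. That factor is zero if $M_i$ is nontrivial and exact if $M_i$ is trivial. The last statement holds on every smooth projective variety of general type, by the theorem of Popa and Schnell \cite{PS}.
\end{proof}

\begin{remark}
The zeros of $\alpha$ can be seen directly. Near a vertex choose the coordinates $x_i$ in the proof of Proposition \ref{first} so that $dz_i=d(x_i^3)$. In the chart $(x_1,r,v,w)=(x_1,x_2^3,x_3/x_2,x_4/x_2)$ we have
$$\alpha=d\big(\gamma_1x_1^3+r\,(\gamma_2+\gamma_3v^3+\gamma_4w^3)\big).$$
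This form vanishes along a smooth plane cubic, with transversal singularity $A_2$. The group $H/H_1$ acts freely on the cubic, and with eigenvalues $\zeta,\zeta^2$ on the transversal vanishing cohomology. On $X$ the vanishing cycles thus form a local system without cohomology on an elliptic curve. Singularities which cohomology does not detect are the subject of \cite{CK,CKSW1}.
\end{remark}

\subsection{Smooth minimal models and finer invariants}
The fourfolds $X_N$ and $Y_N$ are not minimal, and our arguments control only their rational cohomology. Two questions remain in dimension four.

\begin{question}
Do the Betti numbers bound the volume of a smooth projective fourfold with nef canonical divisor? Is the volume of an arbitrary smooth projective fourfold bounded in terms of its diffeomorphism type?
\end{question}

\end{document}
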